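# Character sheaves and Kazhdan–Lusztig bases with unequal parameters

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathbf k$ be an algebraic closure of the field $\mathbf F_q$ of characteristic $p$. Let $G$ be a reductive group over $\mathbf k$, possibly disconnected, with Frobenius map $F$. No condition is imposed on $p$ or $q$.

Suppose that $G$ is connected, $P=LU$ is an $F$-stable parabolic subgroup with $F$-stable Levi subgroup $L$, and $\rho$ is a cuspidal character of $L^F$. The commuting algebra of the representation induced from $\rho$ is an extended Hecke algebra, in general with unequal parameters. When $L$ is a split torus and $\rho=1$, its canonical basis is given by the intersection cohomology of Schubert varieties [KL]. In general the polynomials $p_{y,w}$ defining this basis can have negative coefficients, so they are not Poincaré polynomials.

Lusztig proposed the following substitute. The standard basis element $T_w$ is a function on a piece of $G/U$, and it comes from a character of a component $M_w$ of the disconnected group $N_GL$. Expand that character in character sheaves on $M_w$, and replace each of them by its intersection cohomology extension to $G/U$. These extensions are parabolic character sheaves [L4], in the form given in [L5, V, §26]. Call the resulting function $T_w^\sharp$.

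**Theorem 1.** *For every connected $G$ and every cuspidal pair $(L,\rho)$, the function $T_w^\sharp$ is the canonical basis element $\sum_y p_{y,w}(\sqrt q)\,T_y$. The same holds for the affine Hecke algebras attached to parahoric subgroups of $G(\mathbf F_q((t)))$.*

See 6.2 and 7.2 for precise statements. For finite groups and unipotent $\rho$ this is, up to normalization, Conjecture 27.12 of [L3]. Apart from the case where $L$ is a torus, the only earlier verification known to me is that of [L7], for a Levi subgroup of type $B_2$ in a group of type $B_4$; see also [L8].

The main obstacle is that the coefficients in the expansion on $M_w$ might involve $q$. The following result, made precise in 4.3, removes it.

**Theorem 2.** *On any component of any reductive group, an irreducible character is a combination of character sheaves whose coefficients are pure of weight zero as the field $\mathbf F_q$ varies.*

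For connected groups with connected centre, Shoji [Sh] determined the coefficients up to scalars of absolute value 1. Further classical groups are treated in [W], [Bo]. The idea of varying the field is present in Shoji's work. The proof here uses no classification of characters or of character sheaves, and it does not compute the coefficients.

Section 1 contains preliminaries. In Section 2 we check the cleanness hypothesis under which orthogonality is proved in [L5, V, §24]. Cleanness was known for connected groups [L1], [L6] and, under a restriction on $p$, for unipotent character sheaves on disconnected groups [L5, X]. Section 3 shows that character sheaves are virtual characters away from finitely many primes; for connected $G$ and large $q$ this also follows from [L2]. Theorem 2 is deduced in Section 4. Section 5 computes the effect of Verdier duality by means of intertwining functors, and Sections 6 and 7 prove Theorem 1.

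*Notation.* We fix a prime $l\ne p$ and identify $\bar{\mathbf Q}_l$ with $\mathbf C$. The complex conjugate of $x$ is $x^c$, and $\mathbb D$ is Verdier duality. A *Weil complex* on a variety $Y$ over $\mathbf F_q$ is a complex $K$ with an isomorphism $F^*K\cong K$. Its characteristic function on $Y^{F^m}$ is $\chi_{K,m}$, and $\chi_K=\chi_{K,1}$.

All Weil complexes used below arise from local systems with finite monodromy by the six operations, half-integral Tate twists and passage to perverse subquotients. They are therefore mixed, and their Frobenius eigenvalues are algebraic units away from $p$ ([BBD, 5.1], [D]). A reference such as V, 24.18 is to the indicated part of [L5].

## Contents

1. Character sheaves and localization.
2. Orthogonality.
3. Integrality.
4. Purity of characters.
5. The variety $G/U$.
6. The canonical basis.
7. Loop groups.

## 1. Character sheaves and localization

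**1.1.** Let $D$ be a component of $G$ and $B$ a Borel subgroup of $G^0$. For a complex $K$ on $D$, equivariant for conjugation by $B$, let $\operatorname{Av}(K)$ be its direct image under the proper map $G^0\times^BD\to D$.

For $\nu\ge1$ prime to $p$, let $\mathcal M_\nu$ be the set of $B$-equivariant simple perverse sheaves $IC(\overline{BgB},\mathcal L)$, where $\mathcal L$ comes from a local system of rank 1 and order dividing $\nu$ on $U_B\backslash BgB/U_B$. Let $\hat D_\nu$ be the finite set of simple perverse sheaves on $D$ that occur, up to shift, as direct summands of some $\operatorname{Av}(K)$ with $K\in\mathcal M_\nu$. The members of $\bigcup_\nu\hat D_\nu$ are the *character sheaves* on $D$ (VI, §28). We use the following known facts.

(a) Character sheaves are admissible. The functor $\operatorname{res}$ of V, 23.3 takes a character sheaf to a direct sum of character sheaves; in particular, cuspidal character sheaves are strongly cuspidal (VI, §§30, 31).

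(b) If $F(D)=D$, the characteristic functions of the $F$-stable admissible complexes on $D$ form a basis of the $G^{0F}$-invariant functions on $D^F$ (IV, 21.21).

(c) The characteristic functions of the $F$-stable character sheaves on $G^0$ span the class functions on $G^{0F}$ ([L1, 25.2], [L6]).

We write $*$ for convolution, formed with compact supports. The next argument goes back to [Gi], [MV].

**Lemma 1.2.** *If $A\in\hat D_\nu$ and $K'$ is any $G^0$-equivariant complex on a component $D'$, then all perverse constituents of $A*K'$ lie in $(DD')^\wedge_\nu$.*

A shift of $A$ is a summand of $\operatorname{Av}(K)$ with $K\in\mathcal M_\nu$, and $\operatorname{Av}(K)*K'=\operatorname{Av}(K*K')$. The complex $K*K'$ is equivariant for conjugation by $B$. Like $K$, it is also equivariant for left translation by $U_B$ and by $\nu$-th powers in a maximal torus of $B$. Hence its perverse constituents lie in $\mathcal M_\nu$, and the lemma follows.

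**Proposition 1.3.** *Every admissible complex on $D$ is a character sheaf.*

We may assume that $D$ and the complex are $F$-stable. By 1.1(c), the unit $\delta_1$ for convolution is a combination of characteristic functions of character sheaves on $G^0$. By 1.1(b) and 1.2, every invariant function $f=\delta_1*f$ on $D^F$ is a combination of characteristic functions of character sheaves on $D$. These form a subset of the basis 1.1(b), so they form all of it.

**1.4.** Let $g\in D$ and let $H\subset Z_{G^0}(g)$ be a torus. It acts trivially on $gH$ by conjugation. The ring $\mathsf S_H=H^*(BH)$ of polynomial functions on $\mathfrak h=X_*(H)\otimes\bar{\mathbf Q}_l$ acts on every $H$-equivariant complex.

For $\tau\in\mathfrak h$, let $Z_\tau$ be the smallest subtorus of $H$ whose cocharacter space contains $\tau$. A generic cocharacter of $Z_\tau$ defines a parabolic subgroup $P_\tau$ of $G^0$ with Levi subgroup $Z_{G^0}(Z_\tau)$. Both are normalized by $g$. Let $\operatorname{res}_\tau$ be the corresponding restriction functor.

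**Lemma 1.5.** *Let $A$ be a $G^0$-equivariant complex on $D$. There is a homogeneous $f\in\mathsf S_H$ with $f(\tau)\ne0$ which acts as zero on the cone of the natural map $(\operatorname{res}_\tau A)|_{gH}\to A|_{gH}$.*

Up to shift, the cone is the direct image with compact supports of $A$ from $gH\times(U_{P_\tau}-\{1\})$ to $gH$. As an $H$-variety, $U_{P_\tau}$ is a vector space whose weights do not vanish at $\tau$. Let $f$ be the product of these weights. It is the equivariant Euler class, so it vanishes on the complement of the origin and acts as zero on every equivariant complex there.

## 2. Orthogonality

**Proposition 2.1.** *Every cuspidal local system on an isolated stratum of $G$ is strongly cuspidal and clean.*

Strong cuspidality follows from 1.3, 1.1(a) and V, 23.3(a). We prove cleanness.

By V, 23.4 we may assume that the stratum is $Z\mathbf c\subset D$, where $Z={}^D\mathcal Z^0_{G^0}$ and $\mathbf c$ is a unipotent class, and that the local system is pulled back from $\mathbf c$. Replacing $G$ by $\langle D\rangle/Z$, we may assume that $Z=1$. Let $A$ be the perverse intersection complex of the local system. We show:

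(a) $\operatorname{Ext}^i_{G^0}(A,A')=0$ *for $i>0$ and every $G^0$-equivariant perverse sheaf $A'$ on $\bar{\mathbf c}$.*

Let $g\in\bar{\mathbf c}$ and let $H$ be a maximal torus of $Z_{G^0}(g)$. If $\tau\ne0$, then $Z_\tau$ is not central in $G^0$, since $Z=1$. Hence $\operatorname{res}_\tau A=0$, and by 1.5 the stalk $A_g$ is killed by a polynomial that does not vanish at $\tau$.

It follows that, for any bounded $H$-equivariant complex $C$ on a point, the finitely generated $\mathsf S_H$-module $\operatorname{Ext}^*_H(A_g,C)$ is supported at $0$. So it is finite-dimensional. The same is true with $Z_{G^0}(g)$ in place of $H$, since the Ext groups for $Z_{G^0}(g)$ inject into those for $H$. As $\bar{\mathbf c}$ has finitely many orbits, $\operatorname{Ext}^*_{G^0}(A,A')$ is finite-dimensional.

Suppose that it is nonzero, with top degree $i$. The cohomology of $G^0$ has top degree $\dim G$. In the spectral sequence
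$$\operatorname{Ext}^a_{G^0}(A,A')\otimes H^b(G^0)\Longrightarrow\operatorname{Ext}^{a+b}(A,A')$$
the top corner survives, so $\operatorname{Ext}^{i+\dim G}(A,A')\ne0$.

On the other hand, $R\mathcal Hom(A,A')$ is the $!$-restriction of the perverse sheaf $\mathbb DA\boxtimes A'$ to the diagonal of $D\times D$. The diagonal is locally defined by $\dim G$ equations, so this complex lies in perverse degrees $\le\dim G$. Since $D$ is affine, its cohomology vanishes in degrees $>\dim G$ [BBD, 4.1]. Thus $i\le0$, which proves (a).

The restriction of $A$ to $\bar{\mathbf c}-\mathbf c$ lies in negative perverse degrees. If it were nonzero, its top perverse cohomology sheaf $A'$ would give a nonzero map $A\to A'[i]$ with $i>0$. This contradicts (a), and the proposition is proved.

**2.2.** Let $D$ be $F$-stable. For functions on $D^F$ set
$$(f,f')=|G^{0F}|^{-1}\sum_{g\in D^F}f(g)f'(g)^c.$$
An $F$-stable character sheaf is the intersection complex of a local system with finite monodromy. We give it a Weil structure with finite arithmetic monodromy, twisted so that the perverse sheaf is pure of weight $\dim G$.

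If a perverse Weil sheaf $K$ is pure of weight $k$, then by Gabber's theorem (see [Ka, 1.8.1])

(a) $\chi_{\mathbb DK,m}=q^{-mk}\chi_{K,m}^c$.

By 2.1, the hypotheses of V, 24.18 are always satisfied. That proposition, together with (a), 1.1(b) and 1.3, gives:

(b) *the $\chi_A$, for $A$ an $F$-stable character sheaf on $D$, form an orthonormal basis of the $G^{0F}$-invariant functions on $D^F$.*

**2.3.** Let $\Gamma$ be the group generated by $D^F$. It contains $G^{0F}$, with cyclic quotient. Let $\rho$ be an irreducible character of $G^{0F}$ fixed by $\Gamma$. A *twisted character of $D^F$ over $\rho$* is a root of unity times the restriction to $D^F$ of an extension of $\rho$ to $\Gamma$.

Choosing one for each such $\rho$ gives a second orthonormal basis of the invariant functions. Convolution with the class functions on $G^{0F}$ is diagonal in this basis and separates its members.

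## 3. Integrality

**Theorem 3.1.** *There is a finite set $\Sigma$ of primes, depending on $G$ but not on $F$, such that $(\chi_A,\phi)$ is integral away from $\Sigma$ for every $F$-stable character sheaf $A$ on $D$ and every twisted character $\phi$ of $D^F$.*

The proof is given in 3.3.

**Lemma 3.2.** *Let $g\in D^F$ and let $H\subset Z_{G^0}(g)$ be an $F$-stable torus. Then $x\mapsto\chi_A(gx)$ is a combination of characters of $H^F$ with coefficients integral away from $p$.*

Let $K=A|_{gH}$. Call a simple perverse sheaf on $gH$ *$Z$-monodromic*, for a subtorus $Z\subset H$, if it is equivariant for translation by $z^\nu$ ($z\in Z$) for some $\nu$ prime to $p$.

Fix an $F$-stable perverse constituent $\mathcal P$ of $K$, and let $Z$ be the largest subtorus for which $\mathcal P$ is monodromic. Then $Z$ is $F$-stable, and $\chi_{\mathcal P}$ transforms under $Z^F$ by a character. Hence $|H^F/Z^F|\,\chi_{\mathcal P}$ is a combination of characters of $H^F$ with coefficients integral away from $p$.

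Let $\mu$ be the alternating sum of the multiplicity spaces of $\mathcal P$ in the ${}^pH^a(K)$, a virtual Frobenius module. It is enough to show:

(a) $\operatorname{tr}(F,\mu)/|H^F/Z^F|$ *is integral away from $p$.*

Regard $K$ as a complex on $gH\times BH$. Let $\pi$ be the projection to $gH$, and put $\mathcal N=\bigoplus_i{}^pH^i(\pi_*K)$. This is a graded $\mathsf S_H$-module in the category of perverse sheaves. There is a spectral sequence with finitely many rows
$${}^pH^*(K)\otimes\mathsf S_H\Longrightarrow\mathcal N.\tag{b}$$
So $\mathcal N$ is noetherian, and the socle filtrations of its graded pieces have bounded length. These filtrations are stable under $\mathsf S_H$ and $F$. Therefore
$$N=\bigoplus_j\operatorname{Hom}(\mathcal P,\operatorname{soc}_{j+1}\mathcal N/\operatorname{soc}_j\mathcal N)$$
is a finitely generated graded $\mathsf S_H$-module with an action of $F$.

By (b) we have $[N]=\mu\cdot[\mathsf S_H]$. Here brackets denote alternating sums of Frobenius modules; each eigenvalue occurs only finitely often, because the weights tend to infinity.

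Let $\tau\in\mathfrak h$ lie outside the cocharacter space of $Z$. Then $\mathcal P$ is not $Z_\tau$-monodromic. By 1.1(a), $\operatorname{res}_\tau A$ is a sum of admissible complexes on the coset $gZ_{G^0}(Z_\tau)$, which is centralized by $Z_\tau$. So all perverse constituents of $(\operatorname{res}_\tau A)|_{gH}$ are $Z_\tau$-monodromic (V, 25.4(a)).

For $f$ as in 1.5, multiplication by $f$ on $K$ factors through a shift of $(\operatorname{res}_\tau A)|_{gH}$. Hence $\mathcal P$ is not a constituent of $f\mathcal N$, and $fN=0$.

Thus $N$ is killed by a power of the kernel of $\mathsf S_H\to\mathsf S_Z$. Filter $N$ by the powers of this ideal and take minimal free resolutions over $\mathsf S_Z$. This gives $[N]=V\cdot[\mathsf S_Z]$ for a finite-dimensional virtual Frobenius module $V$, whose eigenvalues are units away from $p$. Comparing the two formulas for $[N]$, we obtain
$$\operatorname{tr}(F,\mu)=\operatorname{tr}(F,V)\det\bigl(1-F^*\mid X^*(H/Z)\bigr)=\pm\operatorname{tr}(F,V)\,|H^F/Z^F|.$$
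This proves (a) and the lemma.

**3.3.** We prove Theorem 3.1. The component groups of the centralizers $Z_{G^0}(g)$, $g\in G$, have bounded order. Let $\Sigma$ consist of $p$, the primes $\le\dim G+1$, and the primes dividing one of these orders or $|G/G^0|$.

Let $r\notin\Sigma$ be a prime. Extend $\chi_A$ by zero to a class function on $\Gamma$. By Brauer's induction theorem [Se, §10.2], it suffices to show that its inner products with the characters of each $r$-elementary subgroup $C\times Q$ of $\Gamma$ are integral at $r$. Here $C$ is cyclic of order prime to $r$ and $Q$ is an $r$-group. So it suffices to show, for $g\in C\cap D$, that $x\mapsto\chi_A(gx)$ is an $r$-integral combination of characters of $Q$.

By the choice of $\Sigma$, the group $Q$ lies in $Z_{G^0}(g)^0$. Its image in the reductive quotient of this group normalizes an $F$-stable maximal torus [SS, II, 5.19]. It lies in that torus, since $r$ does not divide the order of the Weyl group. By the Schur–Zassenhaus theorem, $Q$ itself lies in an $F$-stable torus of $Z_{G^0}(g)$. Lemma 3.2 now applies, and the theorem is proved.

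## 4. Purity of characters

**4.1.** We say that a property holds for *$m$ near 1* if it holds for all positive integers $m\equiv1\pmod N$, for some $N$. Two functions of $m$ are identified when they agree near 1. In particular the value at $m=1$ is well defined.

Let $\Lambda$ be the group of algebraic numbers all of whose conjugates have the same absolute value $q^{i/2}$, for some $i\in\mathbf Q$, called the weight. Let $\mathcal R$ be the $\bar{\mathbf Q}$-algebra spanned by the functions $m\mapsto\lambda^m$, $\lambda\in\Lambda$. Roots of unity give constant functions, and $\mathcal R$ is the group algebra of the $\mathbf Q$-vector space $\Lambda/\mu_\infty$. It is thus a union of Laurent polynomial rings. It is a normal domain, its projective modules of rank 1 are free, and its units are the monomials $C\lambda^m$.

The ring $\mathcal R$ is graded by weight:
$$\mathcal R=\bigoplus_{i\in\mathbf Q}\mathcal R_0v^i,\qquad v(m)=q^{m/2}.$$
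Complex conjugation preserves the grading. We record five facts.

(a) *If $x\in\mathcal R$ and $x(1)\ne0$, then $x(m)\ne0$ for $m$ near 1.* Reduce modulo a prime at which $x(1)$ and all the numbers occurring in $x$ are units.

(b) *An element of $\mathcal R$ with finitely many values is constant.* This holds because $\mathcal R$ is a domain.

(c) *A unit with positive values is $Cv^i$, with $C>0$.*

(d) *If $\sum_jx_jx_j^c\in\mathcal R_0$, then every $x_j$ lies in $\mathcal R_0$.* The terms of highest weight in the sum cannot cancel, and neither can those of lowest weight.

(e) *Let $a,b\in\mathcal R$ with $b(1)\ne0$. If the numbers $a(m)/b(m)$, for $m$ near 1, are integral away from a fixed finite set of primes, then $a/b\in\mathcal R$.*

For (e) we use the Hadamard quotient theorem [P]: a quotient of two linear recurrence sequences whose terms lie in a finitely generated ring is a linear recurrence sequence. It shows that $a/b$ is an exponential polynomial. The ring of exponential polynomials is a free $\mathcal R$-module with a basis containing $1$, so $a/b\in\mathcal R$.

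**4.2.** Let $Y$ be a variety over $\mathbf F_q$. Let $\mathbf K(Y)$ be the $\mathcal R$-module spanned by the families $\boldsymbol\chi_K=(\chi_{K,m})_m$, for $K$ a Weil complex.

Fix an integer $k$ and normalize the geometrically simple perverse Weil sheaves to be pure of weight $k$. Their families, one for each geometric isomorphism class, form a basis of $\mathbf K(Y)$. They span because constituents that are not $F$-stable contribute nothing for $m$ near 1. They are independent for large $m$ by [Ka, 1.7.2].

Give this basis weight 0, so that $\mathbf K(Y)$ is graded. Let $\mathbf K(Y)_{<0}$ be the part of negative weight. Let $\mathbf f\mapsto\overline{\mathbf f}$ be the $\mathcal R_0$-linear involution that fixes the basis and sends $v^i$ to $v^{-i}$. Then:

(a) $\overline{\boldsymbol\chi_K}=v^{2k}\boldsymbol\chi_{\mathbb DK}^c$ for every Weil complex $K$, by 2.2(a).

(b) An element of $\mathbf K(Y)_{<0}$ fixed by the involution is zero.

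(c) If $j$ is a locally closed imbedding into $Y$ and $K$ is perverse and pure of weight $k$, then $\boldsymbol\chi_{j_!K}-\boldsymbol\chi_{j_{!*}K}\in\mathbf K(Y)_{<0}$.

For (c), note that the cone of $j_!K\to j_{!*}K$ has weights $\le k$ and lies in negative perverse degrees. On a component of $G$ we take $k=\dim G$, as in 2.2.

**Theorem 4.3.** *Let $\phi$ be a twisted character of $D^F$. There are finitely many $F$-stable character sheaves $A$ on $D$ and elements $\xi_A\in\mathcal R_0$ such that $\boldsymbol\phi=\sum_A\xi_A\boldsymbol\chi_A$ satisfies*
$$\boldsymbol\phi_1=\phi,\qquad\boldsymbol\phi_m=\kappa(m)\phi_m\quad\text{for $m$ near 1}.$$
*Here $\phi_m$ is a twisted character of $D^{F^m}$, and $\kappa(m)$ has absolute value 1 and is a unit away from a finite set of primes independent of $m$.*

Choose $\nu$ such that $\phi$ lies in the span of the $\chi_A$, $A\in\hat D_\nu^F$. For $m$ near 1, the $F^m$-stable members of $\hat D_\nu$ are the $F$-stable ones. Let $V_m$ be the span of their characteristic functions $\chi_{A,m}$. By 1.2, $V_m$ is stable under convolution with all class functions on $G^{0F^m}$. So it has a basis of twisted characters.

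Choose a $\bar{\mathbf Q}$-valued class function on $G^{0F}$ that acts on $V_1$ with distinct eigenvalues. Expand it in character sheaves, and extend it to a family by keeping the coefficients constant. In the bases $(\chi_{A,m})_A$, convolution with this family is given by a matrix $E$ over $\mathcal R$. The discriminant $\mathsf d$ of its characteristic polynomial is nonzero at $m=1$, hence for $m$ near 1.

Let $\Pi_1,\dots,\Pi_r$ be the spectral projectors of $E$, defined over the splitting field of its characteristic polynomial. We show:

(a) *the entries of the $\Pi_j$ lie in $\mathcal R$.*

For fixed $A,A'$, the polynomial $\prod_j\bigl(X-(\Pi_j)_{A,A'}\bigr)$ has coefficients in $\mathcal R[\mathsf d^{-1}]$. By 2.2(b), its value at $m$ has roots $(\chi_{A',m},\psi)(\psi,\chi_{A,m})$, where $\psi$ runs through a basis of $V_m$ consisting of twisted characters. By 3.1 these roots are integral away from $\Sigma$. By 4.1(e), the polynomial has coefficients in $\mathcal R$. So the entries of the $\Pi_j$ are integral over $\mathcal R$.

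All these data are defined over a Laurent polynomial subring of $\mathcal R$, the coordinate ring of a torus. Consider the normalization of this torus in the splitting field. The Galois group permutes the $\Pi_j$ faithfully. At each point of the normalization the $\Pi_j$ specialize to nonzero orthogonal idempotents, which are distinct. Hence the inertia groups are trivial and the covering is étale.

A connected finite étale covering of a torus in characteristic zero is an isogeny. Since $\Lambda$ is divisible, it splits over $\mathcal R$. This proves (a).

Let $\Pi$ be the projector whose value at $m=1$ has image $\mathbf C\phi$. Its image is free of rank 1. Let $(\xi_A)$ be a generator; its coordinates generate the unit ideal. For $m$ near 1, $\Pi(m)$ is the orthogonal projector onto the line spanned by a twisted character $\phi_m$. Therefore
$$\Pi_{A,A'}=\xi_A\xi_{A'}^c\Big/\sum_{A''}\xi_{A''}\xi_{A''}^c.$$
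The numerators generate the unit ideal, so the denominator is a unit. By 4.1(c) we may rescale so that $\sum_A\xi_A\xi_A^c=1$. By 4.1(d), every $\xi_A$ then lies in $\mathcal R_0$.

We now have $\boldsymbol\phi_m=\kappa(m)\phi_m$ with $|\kappa(m)|=1$, and we may take $\phi_1=\phi$, $\kappa(1)=1$. By 3.1, $\kappa(m)=\sum_A\xi_A(m)(\chi_{A,m},\phi_m)$ is integral away from a fixed finite set of primes. So is its inverse $\kappa(m)^c$. The theorem is proved.

**4.4.** The coordinates of $\boldsymbol\phi$ generate the unit ideal. Consequently, if $a$ is any function of $m$ with $a\boldsymbol\phi\in\mathbf K(D)$, then $a\in\mathcal R$.

## 5. The variety $G/U$

**5.1.** From now on $G$ is connected and $P=LU$ is as in the Introduction. Let $X=G/U$. On $X$, and on the components of $N_GL$, we take $k=\dim L$ in 4.2.

Let $M=Ln$ be an $F$-stable component of $N_GL$. We choose $n\in M^F$ normalizing an $F$-stable Borel subgroup $B_L$ of $L$ and an $F$-stable maximal torus in it. Let $j:UMU/U\to X$ be the inclusion. The map
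$$\lambda:UMU/U\to M,\qquad uhU\mapsto h,$$
is an affine space bundle of rank $d=\dim U/(U\cap n^{-1}Un)$.

For a character sheaf $A$ on $M$, put $A^\sharp=(j_{!*}\lambda^*A[d])[-d]$. The variety $X$ is a fibre of the projection from $Z_{J,G}$ to the variety of conjugates of $P$, where $J$ is the type of $P$. Up to shift, $A^\sharp$ is the restriction to this fibre of the sheaf $\hat A$ of V, 26.3.

We regard functions on $X^F$ as functions on $G^F$ and convolve them with the measure for which $U^F$ has mass 1. The characteristic function $e$ of $U^F$ is then an idempotent. A function $\phi$ on $M^F$ is identified with $\sum_h\phi(h)h$. If $\phi=\sum_A\xi_A\chi_A$ is $L^F$-invariant, define
$$\Delta(\phi)=q^{-d/2}\sum_A\xi_A\chi_{j_!\lambda^*A}=q^{d/2}e\phi e,\qquad\Delta(\phi)^\sharp=q^{-d/2}\sum_A\xi_A\chi_{A^\sharp}.$$
The second function does not depend on the chosen Weil structures.

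The same definitions apply to families, with $v$ in place of $q^{1/2}$. If $\boldsymbol\phi$ is an $\mathcal R_0$-combination of character sheaves, then 4.2 gives
$$\overline{\Delta(\boldsymbol\phi)^\sharp}=\Delta(\boldsymbol\phi)^\sharp,\qquad\Delta(\boldsymbol\phi)^\sharp-\Delta(\boldsymbol\phi)\in\mathbf K(X)_{<0}.\tag{a}$$

**5.2.** Define $a,b:G/(U\cap n^{-1}Un)\to X$ by $a(g)=gU$ and $b(g)=gn^{-1}U$. Put
$$I_{n,!}=a_!b^*[d](d/2),\qquad I_{n,*}=a_*b^*[d](d/2).$$
Verdier duality exchanges these functors, and $I_{n^{-1},!}$ is left adjoint to $I_{n,*}$. On characteristic functions, $I_{n,!}$ acts as $(-1)^dI_n$, where $I_nf=q^{d/2}fne$. We recall two facts.

(a) The operator $I_n$ is injective on functions on $X^F$ ([DD], [HL2]).

(b) If $P$ is a Borel subgroup, then $I_{n,*}$ and $I_{n^{-1},!}$ are inverse equivalences on Bruhat-constructible complexes with Kummer monodromy ([BB]; see [LY, §3] for this setting).

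For a complex $A$ on $M$, let $A^\circ$ be its translate by $n^{-1}$. It is a complex on $L=P/U$, which we extend by zero to $X$. The map $a$ identifies $b^{-1}(P/U)$ with $UMU/U$, so
$$I_{n,!}A^\circ=j_!\lambda^*A[d](d/2).$$

The following lemma extends (b). Compare [Y] for a related use of intertwining functors.

**Lemma 5.3.** *If $A$ is a character sheaf on $M$, the counit $I_{n^{-1},!}I_{n,*}A^\circ\to A^\circ$ is an isomorphism.*

The counit is compatible with direct summands. So we may replace $A$ by $\operatorname{Av}(K)$, where $K\in\mathcal M_\nu$ is formed on $M$ with respect to $B_L$.

The complex $K^\circ$ is pulled back from $G/U_B$, where $B=B_LU$. Since $n$ normalizes $B_L$, this pullback carries the functors of 5.2 for $B$ to those for $P$. By 5.2(b), the counit is an isomorphism for $K^\circ$.

Next, $\operatorname{Av}(K)^\circ$ is the direct image of a complex $\tilde K$ under the proper projection $L/B_L\times X\to X$. The pullback of $\tilde K$ to $L\times X$ is obtained from $\bar{\mathbf Q}_l\boxtimes K^\circ$ by the automorphism
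$$(h,gU)\mapsto(h,\,hg\,nh^{-1}n^{-1}U).$$
The functors of 5.2, applied to the second factor, commute with left translations. They also commute with right translations by $L$, up to conjugation by $n$. By smooth base change, the counit is therefore an isomorphism for $\tilde K$. These functors and the counit commute with proper direct image along $L/B_L$. The lemma follows.

**Corollary 5.4.** *If $\boldsymbol\phi$ is an $\mathcal R_0$-combination of character sheaves on $M$, then for $m$ near 1*
$$I_{n^{-1}}\overline{\Delta(\boldsymbol\phi)}=e\boldsymbol\phi n^{-1}.$$

We may assume that $\boldsymbol\phi=\boldsymbol\chi_A$. By 4.2(a),
$$\overline{\Delta(\boldsymbol\chi_A)}=(-1)^dv^{2k}\boldsymbol\chi^c_{I_{n,*}(\mathbb DA)^\circ}.$$
The operator $I_{n^{-1}}$ commutes with complex conjugation, and $\mathbb DA$ is a character sheaf. By 5.3 and 2.2(a), applying $I_{n^{-1}}$ gives $v^{2k}\boldsymbol\chi_{(\mathbb DA)^\circ}^c=\boldsymbol\chi_{A^\circ}$, as required.

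## 6. The canonical basis

**6.1.** Let $\rho$ be an irreducible cuspidal character of $L^F$, and let $\epsilon=\rho(1)|L^F|^{-1}\rho$ be the associated idempotent. Let $W_\rho$ be the stabilizer of $\rho$ in $(N_GL/L)^F$. For $w\in W_\rho$, write $M_w$ for the corresponding component and $d_w$ for the integer $d$ of 5.1.

Choose a twisted character $\phi_w$ of $M_w^F$ over $\rho$, with $\phi_1=\rho$, and put
$$u_w=\rho(1)|L^F|^{-1}\phi_w,\qquad T_w=\Delta(u_w).$$
With $f^*(g)=f(g^{-1})^c$, we have $u_wu_w^*=u_w^*u_w=\epsilon$. The $T_w$ form a basis of the Hecke algebra $\mathcal H_\rho$, which consists of the functions $f=\epsilon ef e\epsilon$ that commute with $L^F$. Its unit is $T_1=\epsilon e$.

We recall its structure from [HL1]; see also [C, Ch. 10]. Let $L_\alpha$ be minimal among the $F$-stable Levi subgroups of $F$-stable parabolic subgroups that properly contain $L$. Suppose that $L_\alpha$ contributes a reflection $s_\alpha$ to $W_\rho$. The character of $L_\alpha^F$ induced from $\rho$ then has two irreducible constituents. Let $q_\alpha\ge1$ be the ratio of their degrees.

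The $s_\alpha$ with $q_\alpha>1$ generate a Coxeter group $W^0$, and $W_\rho=W^0\rtimes\Omega$. The $\phi_w$ can be chosen so that, for $s$ a simple reflection of $W^0$, for $x,y\in W^0$ and for $\omega\in\Omega$,
$$T_s^2=T_1+(q_s^{1/2}-q_s^{-1/2})T_s,\qquad T_s^*=T_s,$$
$$T_xT_y=T_{xy}\ \text{ if }l(xy)=l(x)+l(y),\qquad T_xT_\omega=T_{x\omega},\qquad T_\omega T_\omega^*=T_1.$$

The scalars needed to reach this normalization are roots of unity, so the $\phi_w$ remain twisted characters. Indeed, the normalization amounts to $u_s^2=\epsilon$, a choice of sign for $u_s$, and the rules $u_{xy}=u_xu_y$, $u_{x\omega}=u_xu_\omega$. For arbitrary twisted characters, the cocycle defined by the $u_w$ takes roots of unity as values, as one sees by taking determinants.

Write $q_s=q^{\mathsf L(s)}$. Then $\mathsf L$ is a positive weight function on $W^0$. Consider the generic Hecke algebra of $(W^0,\mathsf L)$, with relations $(T_s-v^{\mathsf L(s)})(T_s+v^{-\mathsf L(s)})=0$. Its canonical basis element $\sum_{y\le x}p_{y,x}(v)T_y$ is characterized as follows [L3, 5.2]. It is fixed by the involution $v\mapsto v^{-1}$, $T_y\mapsto T_{y^{-1}}^{-1}$; moreover $p_{x,x}=1$, and $p_{y,x}$ involves only negative powers of $v$ for $y<x$.

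**Theorem 6.2.** *For $x\in W^0$ and $\omega\in\Omega$,*
$$T_{x\omega}^\sharp=\sum_{y\le x}p_{y,x}(\sqrt q)\,T_{y\omega}.$$

The proof occupies 6.3–6.6.

**6.3.** Apply 4.3 to $\rho$ and to the $\phi_w$. We obtain families $\boldsymbol\rho=\boldsymbol\phi_1$ and $\boldsymbol\phi_w$, with $\boldsymbol\rho_m$ proportional to an irreducible character $\rho_m$ of $L^{F^m}$. We show:

(a) *for $m$ near 1, $\rho_m$ is cuspidal, $W_{\rho_m}=W_\rho$, and $(\boldsymbol\phi_w)_m$ is proportional to a twisted character over $\rho_m$.*

For $m$ near 1, $F^m$ and $F$ act in the same way on the Dynkin diagram and on the Weyl group. By 1.1(a) and 2.2(b), the square norm of a proper Harish-Chandra restriction of $\boldsymbol\rho$ lies in $\mathcal R$. By the Mackey formula it is an integer bounded in terms of the Weyl group. It vanishes at $m=1$, so it vanishes identically by 4.1(b).

Likewise, $|(\boldsymbol\rho,\boldsymbol\rho\circ\operatorname{Ad}n)|^2\in\mathcal R$ takes only the values 0 and 1, so it is constant. Finally, $(\boldsymbol\rho*\boldsymbol\phi_w,\boldsymbol\phi_w)\in\mathcal R$ is nonzero at $m=1$, and 4.1(a) applies. This proves (a).

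Let $T_{w,m}$ be the basis 6.1 of $\mathcal H_{\rho_m}$, and put $\mathsf T_w=\Delta(\boldsymbol\phi_w)\in\mathbf K(X)$. Then
$$(\mathsf T_w)_m=\gamma_w(m)T_{w,m},\qquad\gamma_w(m)=\kappa_w(m)|L^{F^m}|/\rho_m(1),$$
where $\kappa_w$ has the properties of $\kappa$ in 4.3 and $\kappa_w(1)=1$.

**Lemma 6.4.** *For $m$ near 1 we have $(\overline{\mathsf T_w})_m=\gamma_w(m)\,(T_{w,m}^*)^{-1}$.*

We omit $m$ from the notation. Write $u_w=zn$ with $z\in\epsilon\mathbf C[L^F]$, so that $z^*z=\epsilon$. Then $T_w^*=q^{d_w/2}en^{-1}ez^*$. For $Y=(T_w^*)^{-1}$, the equation $YT_w^*=\epsilon e$ reads $(I_{n^{-1}}Y)z^*=\epsilon e$.

Multiply on the right by $z$. Since $\epsilon$ commutes with $n$ and $e$, we get
$$I_{n^{-1}}Y=ez=eu_wn^{-1}.$$
By 5.4, $\overline{\mathsf T_w}$ and $\gamma_wY$ have the same image under $I_{n^{-1}}$. They are equal by 5.2(a).

**Lemma 6.5.** *Let $q_\alpha(m)$ be the parameter attached to $L_\alpha$ and $\rho_m$. Then $q_\alpha(m)=q_\alpha^m$ for $m$ near 1.*

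We may assume that $G=L_\alpha$, so that $W_\rho=\{1,s\}$. The quadratic relation of 6.1 can then be arranged even if $q_\alpha(m)=1$.

By 6.4 we have $\overline{\mathsf T_s}=\mathsf T_s-a\mathsf T_1$, where
$$|a(m)|=q_\alpha(m)^{1/2}-q_\alpha(m)^{-1/2}.$$
Restricting to $P/U$ and using 4.4, we see that $a\in\mathcal R$. Since $\overline{\mathsf T_1}=\mathsf T_1$ and the bar map is an involution, $\bar a=-a$.

Apply 4.3 to the two constituents of the character induced from $\rho$, obtaining families $\boldsymbol\pi_+$ and $\boldsymbol\pi_-$. As in 6.3, for $m$ near 1 they are proportional to the two constituents of the character induced from $\rho_m$.

Let $b$ be the absolute value of the ratio of their values at the identity element. Then $b(m)=q_\alpha(m)^{\pm1}$, and we label the two families so that $b(1)=q_\alpha$. The element $b^2$ lies in the fraction field of $\mathcal R$, and
$$b+b^{-1}=aa^c+2\in\mathcal R.$$
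Hence $b^2$ and $b^{-2}$ are integral over $\mathcal R$, so $b^2$ is a unit of $\mathcal R$. By 4.1(c), $b=Cv^i$ with $C>0$.

The element $aa^c+2$ is bar-invariant, so $C=1$ or $i=0$. If $i=0$, then $a\in\mathcal R_0$ by 4.1(d). In that case $a=\bar a=-a$, so $a=0$ and again $C=1$. Thus $b=v^i$, and the lemma follows.

**6.6.** We prove Theorem 6.2. By 6.5, the groups $W^0$, $\Omega$ and the weight function $\mathsf L$ are the same for all $m$ near 1. In the generic Hecke algebra write
$$T_{x^{-1}}^{-1}=\sum_{y\le x}r_{y,x}(v)T_y.$$
By 6.1 we have $(T_{x\omega}^*)^{-1}=T_{x^{-1}}^{-1}T_\omega$. So 6.4 gives
$$\overline{\mathsf T_{x\omega}}=\sum_{y\le x}r_{y,x}(v)\,\frac{\kappa_{x\omega}}{\kappa_{y\omega}}\,\mathsf T_{y\omega}.\tag{a}$$

Take $y=sx<x$, so that $r_{y,x}=v^{-\mathsf L(s)}-v^{\mathsf L(s)}$. Restricting (a) to $M_{y\omega}$ and using 4.4, we see that $r_{y,x}\kappa_{x\omega}/\kappa_{y\omega}\in\mathcal R$. The values of $\kappa_{x\omega}/\kappa_{y\omega}$ are units away from a fixed finite set of primes. By 4.1(e), this ratio lies in $\mathcal R$. It has absolute value 1, so by 4.1(d) it is a unit of $\mathcal R_0$.

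By induction on length, we may therefore multiply the $\boldsymbol\phi_{x\omega}$ by units of $\mathcal R_0$, equal to 1 at $m=1$, so that $\kappa_{x\omega}=\kappa_\omega$ for all $x$ under consideration. Formula (a) then says that the involution of 4.2 acts on the span of the $\mathsf T_{x\omega}$ as the involution of the generic Hecke algebra. Consequently
$$\mathsf C=\sum_{y\le x}p_{y,x}(v)\,\mathsf T_{y\omega}$$
is bar-invariant.

By 5.1(a), each $\mathsf T_{y\omega}$ has weights $\le0$, and
$$\mathsf C\equiv\mathsf T_{x\omega}\equiv\mathsf T_{x\omega}^\sharp\pmod{\mathbf K(X)_{<0}}.$$
Since $\mathsf T_{x\omega}^\sharp$ is also bar-invariant, 4.2(b) gives
$$\mathsf T_{x\omega}^\sharp=\sum_{y\le x}p_{y,x}(v)\,\mathsf T_{y\omega}.\tag{b}$$
Evaluating at $m=1$ and dividing by $|L^F|/\rho(1)$ proves the theorem.

**6.7.** The identity 6.6(b) also determines the individual coefficients of $p_{y,x}$. Write $\phi_{x\omega}=\sum_A\xi_A\chi_A$, with $A$ running over the $F$-stable character sheaves on $M_{x\omega}$. Let $\chi_A^{(i)}$ be the alternating sum of the characteristic functions of the parts of weight $\dim L+i$ in the perverse cohomology sheaves of $A^\sharp|_{M_{y\omega}}$.

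**Corollary 6.8.** *The coefficient of $v^i$ in $v^{d_{x\omega}-d_{y\omega}}p_{y,x}(v)$ is*
$$q^{-i/2}\sum_A\xi_A\,\bigl(\chi_A^{(i)},\phi_{y\omega}\bigr).$$

Restrict 6.6(b) to $M_{y\omega}$, take the component of weight $i$, evaluate at $m=1$ and pair with $\phi_{y\omega}$.

## 7. Loop groups

**7.1.** Let $G$ be connected and put $\mathcal G=G(\mathbf k((t)))$. Fix an $F$-stable Borel subgroup of $G$ and an $F$-stable maximal torus $\mathbf T$ in it. Let $P$ be an $F$-stable standard parahoric subgroup of $\mathcal G$, with pro-unipotent radical $U$, and let $L\cong P/U$ be its Levi subgroup containing $\mathbf T$.

In place of $N_GL$ we use the group generated by $L$ and the elements of $(N_G\mathbf T)(\mathbf k[t,t^{-1}])$ that normalize $L$. The quotient $X=\mathcal G/U$ is an ind-variety in which each $UMU/U$ has finite-dimensional closure. Thus the definitions of 5.1 and 5.2 make sense for complexes with finite-dimensional support.

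Let $\rho$ be an irreducible cuspidal character of $L^F$. By Morris [M, 7.12], the algebra $\mathcal H_\rho$ of compactly supported functions on $G(\mathbf F_q((t)))$ has the structure described in 6.1. Now $W^0$ is in general an affine Weyl group, and the $L_\alpha$ are reductive quotients of parahoric subgroups.

**Theorem 7.2.** *Theorem 6.2 and Corollary 6.8 hold in the setting of 7.1.*

The proofs in Sections 5 and 6 apply once the following four points are checked.

(a) *Theorem 4.3 holds on each $M=Ln$.* The element $n$ acts on $\mathbf T$ through the finite Weyl group, so some power of $\operatorname{Ad}n$ is inner on $L$. Elements of $L(\mathbf k)$ have finite order, so $\operatorname{Ad}n$ has finite order. Hence $M$, with its conjugation action and Frobenius map, is a component of the reductive group $L\rtimes\langle\operatorname{Ad}n\rangle$.

(b) *Statement 5.2(b) holds for Iwahori subgroups.* A reduced expression writes the functors as composites of an isomorphism and of functors attached to simple reflections. The latter are computed along the fibres over the partial affine flag varieties of minimal parahoric subgroups, where 5.2(b) applies in rank one.

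(c) *Statement 5.2(a) holds for compactly supported functions.* By [De], applied to the relative affine Weyl group, the image of $n$ is an element of length zero times a length-additive product of elements $w_Kw_J$. Here $J\subset K$ are $F$-stable sets of simple reflections of finite type, and $w_J,w_K$ are the longest elements. So $I_n$ is a composite of a bijection and of intertwining operators for the finite groups $L_K^F$, applied along the fibres over $(\mathcal G/P_K)^F$. Each of these is injective by [DD], [HL2].

(d) *Only finitely many conditions on $m$ are needed.* The components act on $L$ through a finite group of outer automorphisms, and the $L_\alpha$ fall into finitely many $W_\rho$-orbits. Hence 6.3 and 6.5 fix $W_{\rho_m}$, $W^0$, $\Omega$ and $\mathsf L$ for $m$ near 1. For given $x$ and $\omega$, the argument in 6.6 involves only the finitely many elements $y\omega$ with $y\le x$.

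This completes the proof of Theorem 1.
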